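\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\Cbb}{{\mathbb C}}
\newcommand{\Zbb}{{\mathbb Z}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Hw}{{\mathcal H}^{[w]}}
\newcommand{\Lie}{{\mathfrak L}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\title{Algebraic and polynomial bi-Hamiltonian structures\\ from finite Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study exact semisimple bi-Hamiltonian structures of hydrodynamic type,
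without assuming that they come from solutions to WDVV. The monodromy
Gram matrices of the algebraic structures are shown to be precisely the
Gram matrices of arbitrary sequences of roots of finite Coxeter groups.
Every conjugacy class occurs. The polynomial structures with positive
degrees are classified: they are direct sums of Coxeter orbit spaces,
dispersionless coupled KdV and constrained KP structures, and one
exceptional structure with four fields. The same list describes the
recursion operator of any semisimple pencil at its simple singular points.
\end{abstract}

\section{Introduction and discussion}

A quasihomogeneous solution to the WDVV equations carries a pencil of
Poisson brackets of hydrodynamic type~\cite{DuRev},
\begin{equation}
 \{t^a(x),t^b(y)\}_\lambda=\bigl(g^{ab}(t)-\lambda\eta^{ab}\bigr)\delta'(x-y)
 +\Gamma^{ab}_c(t)\,t^c_x\,\delta(x-y). \label{eq:PB}
\end{equation}
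Polynomial solutions live on the orbit spaces of finite Coxeter
groups~\cite{Saito,DuRev}. B.~Dubrovin conjectured that there are no other
semisimple polynomial solutions with positive degrees, and
C.~Hertling~\cite{Hertling} proved this. Algebraic solutions are expected
to correspond to primitive conjugacy classes, the symmetrized Stokes matrix
being the Gram matrix of a basis of roots~\cite{DuMa}. The underlying
finite orbits of the braid group were studied in~\cite{DuMa,Michel,Stefanov}.
O.~Pavlyk~\cite{Pavlyk} proposed to obtain algebraic solutions from
generalized Drinfeld--Sokolov hierarchies and computed the case $D_4(a_1)$.
Y.~Dinar~\cite{Dinar} constructed them from classical $W$-algebras for the
regular primitive classes of Weyl groups.

The pencils met in these constructions are \emph{exact}: the first bracket
is the Lie derivative of the second along a vector field $e$. An irreducible
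exact semisimple pencil comes from WDVV if and only if $e$ is
flat~\cite{DLZ}. This is a real restriction, which fails already for the
coupled KdV equations~\cite{AF,FP,ABLR}. On the Lie theoretic side,
a generalized Drinfeld--Sokolov hierarchy~\cite{gDS} may be attached to any
conjugacy class $[w]$ and to an element of any positive grade of the
Heisenberg subalgebra $\Hw$, while the conjectures above involve primitive
classes only. We therefore pose both of Dubrovin's questions for all exact
pencils.

For algebraic pencils we determine the possible Gram matrices. They are the
Gram matrices of \emph{all} finite sequences of roots of finite Coxeter
groups, linearly independent or not (Theorem~\ref{thm:alg}). The pencils
realizing them live on Hurwitz spaces of Galois covers of arbitrary genus.
Their flat coordinates are coefficients of a series
$\Lambda\lambda^\nu+\dots$ in $\Hw$, and any class $[w]$ can appear.

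For polynomial pencils with positive degrees we obtain a complete list
(Theorem~\ref{thm:poly}). Each is a direct sum of pencils $B(W,\nu)$, where
$W$ is an irreducible Coxeter group of rank $r$ and Coxeter number $h$, the
number $e^{2\pi i\nu}$ is the eigenvalue of a regular eigenvector, and
$(h-2)\nu<1$. There are four cases.
\begin{equation}
\begin{array}{llll}
 W & \nu & \text{dimension} & \text{structure}\\ \hline
 \text{any} & 1/h & r & \text{orbit space \cite{Saito,DuRev}}\\
 A_1 & n/2,\ n\geqslant2 & n & \text{coupled KdV \cite{AF,FP}}\\
 A_r,\ r\geqslant2 & 1/r & r+1 & \text{constrained KP \cite{LZZ,ALMM}}\\
 A_2 & 2/3 & 4 & \text{section \ref{sec:example}}
\end{array} \label{eq:list}
\end{equation}
The last line corresponds to an energy dependent third order operator, of
the kind considered in~\cite{AFL}. What is new is the completeness of the
list. Hertling's theorem is not used, and follows as a special case. His
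proof rests on a holomorphic multiplication of tangent vectors, which our
pencils need not possess. Finally, the same list gives normal forms for the
recursion operator at simple singular points of any semisimple pencil, with
no exactness or homogeneity assumed (Theorem~\ref{thm:local}). This is a
case of the problem of singular points of Nijenhuis operators~\cite{BKM}.

Two limitations should be stated. The Gram matrix does not determine an
algebraic pencil, and we do not enumerate the pencils sharing one. We also
leave open whether the positive grading in Theorem~\ref{thm:poly} always
exists.

Section~\ref{sec:prel} fixes the notation. Section~\ref{sec:mon} attaches a
sequence of reflections to an exact pencil. Algebraic pencils are
constructed in section~\ref{sec:alg}, and the pencils~\eqref{eq:list} in
section~\ref{sec:models}. The global and local classifications occupy
sections~\ref{sec:class} and~\ref{sec:local}. The exceptional pencil is
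written out in section~\ref{sec:example}.

\section{Preliminaries}\label{sec:prel}

Let $\eta,g$ be holomorphic symmetric contravariant tensors on a connected
complex manifold $M$ of dimension $n$, with $\eta$ everywhere nondegenerate.
They form a \emph{flat pencil} if they define compatible
brackets~\eqref{eq:PB}. Put
\[
 L=g\eta^{-1},\qquad \chi(t,\lambda)=\det(\lambda-L)=\prod_{i=1}^n(\lambda-u_i),
\]
and let $\sigma\colon M\to\Cbb^n$ be given by the coefficients of $\chi$.
The pencil is \emph{semisimple} if the $u_i$ are functionally independent.
From now on ``pencil'' means semisimple flat pencil. We write
$\partial_i=\partial/\partial u_i$.

\begin{proposition}[\cite{Fer}]
In the coordinates $u_i$ one has $L=\diag(u_i)$, and the covariant metrics
$G_\infty=\eta^{-1}$ and $G_\lambda=(\lambda\eta-g)^{-1}$ are
\begin{equation}
 G_\infty=\sum_iH_i\,du_i^2,\qquad
 G_\lambda=\sum_i\frac{H_i\,du_i^2}{\lambda-u_i}. \label{eq:diag}
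\end{equation}
\end{proposition}
Conversely, metrics~\eqref{eq:diag} which are all flat form a pencil,
because their contravariant Christoffel symbols are affine in $\lambda$.

\begin{definition}
A pencil is \emph{exact} if $\Lie_e\eta=0$ and $\Lie_eg=\eta$ for a
holomorphic vector field $e$. It is \emph{algebraic} if the $g^{ab}$ are
algebraic functions of the flat coordinates $t^a$ of $\eta$. It is
\emph{polynomial} if $M=\Cbb^n$, $\eta$ is constant and $g$ is polynomial.
\end{definition}
Exactness means that $e=\sum\partial_i$ and $e(H_i)=0$, see~\cite{FL}. The
pencil is \emph{quasihomogeneous} if the $H_i$ are homogeneous functions of
$u$ of one and the same degree. Degrees always refer to
$E=\sum u_i\partial_i$.

Let $W$ be a finite Coxeter group and $\hh$ its complexified reflection
representation, of dimension $r$. All roots are normalized by
$(\alpha,\alpha)=2$. For $w\in W$ and rational $s$ put
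\[
 \hh_s=\Ker\bigl(w-e^{2\pi is}\bigr),\qquad
 \Hw=\Bigl\{\sum_{s\leqslant s_0}p_s\lambda^s\ \Big|\ p_s\in\hh_s\Bigr\}.
\]
For a Weyl group this is a completion of the Heisenberg subalgebra
of~\cite{KP}, taken modulo the centre. The spaces $\hh_s$ and $\hh_{s'}$
are dual if $s+s'\in\Zbb$, and orthogonal otherwise.

For irreducible $W$ let $\pi=(\pi_1,\dots,\pi_r)\colon\hh\to\hh/W=\Cbb^r$ be
basic invariants, of degrees $d_1\leqslant\dots\leqslant d_r=h$. Recall that
$\sum(d_j-1)=rh/2$ and $d_j+d_{r+1-j}=h+2$. The discriminant $D$ is the
reduced equation of the image of the mirrors, and $D\circ\pi$ has degree
$rh$. A vector is \emph{regular} if it lies on no mirror.

\begin{theorem}[\cite{Springer}]\label{thm:Springer}
Let $\Lambda\in\hh_\nu$ be regular. Then $d\pi_\Lambda$ maps $\hh_s$
isomorphically onto the span of the coordinate axes $j$ with
$s+(d_j-1)\nu\in\Zbb$. In particular the eigenvalues of $w$ are
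$e^{-2\pi i(d_j-1)\nu}$.
\end{theorem}
Indeed, $d\pi_\Lambda$ is invertible, and one differentiates
$\pi\circ w=\pi$ at $\Lambda$.

The braid group acts on sequences in any group by Hurwitz moves
$(\rho,\rho')\mapsto(\rho',\rho'^{-1}\rho\rho')$ of adjacent terms. These
moves bring any subsequence, unchanged, to the front. The full twist on the
first $k$ strands conjugates the first $k$ terms by their product.

\section{Monodromy of exact pencils}\label{sec:mon}

The affine functions of a flat metric in dimension $n$ form a local system
of rank $n+1$. The scalar product $(x,y)$ of the differentials of two such
functions is constant.

Consider $G_\lambda$ near a point where the $u_i$ are distinct coordinates
and $u_1=\lambda$. On the double cover $v^2=\lambda-u_1$ its first term
becomes $4H_1dv^2$, so $G_\lambda$ is holomorphic and nondegenerate there.
We say that a flat metric with this property is \emph{of reflection type}
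along the hypersurface. The isometry $v\mapsto-v$ is then an orthogonal
reflection in flat coordinates. Thus the local monodromy is
\begin{equation}
 \rho(x)=x-(x,\alpha)\,\alpha,\qquad(\alpha,\alpha)=2, \label{eq:refl}
\end{equation}
where $\alpha$ is an affine function odd in $v$, unique up to sign.

Let the pencil be exact. Then $G_\lambda$ is invariant under simultaneous
translation of $\lambda$ and all $u_i$. The functions $x(u,\lambda)$ which
are affine for $G_\lambda$ and satisfy $(\partial_\lambda+e)x=0$ therefore
form a local system on $\{\chi\ne0\}$. Let $F$ be its stalk at
$(u^0,\lambda_0)$, with $u^0$ generic and $\lambda_0\gg0$. A distinguished
system of paths from $\lambda_0$ to the points $u^0_i$ gives vectors
$\alpha_1,\dots,\alpha_n\in F$ and reflections $\rho_1,\dots,\rho_n$.

\begin{definition}
The matrix $K_{ij}=(\alpha_i,\alpha_j)$, taken up to Hurwitz moves and
changes of signs, is the \emph{Gram matrix} of the pencil.
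\end{definition}
It plays the role of the symmetrized Stokes matrix of a Frobenius manifold.

The following lemma is J.~Michel's argument~\cite{Michel}, extended to
degenerate forms. Let $F$ be any finite dimensional complex space with a
symmetric bilinear form, and let $\rho_1,\dots,\rho_n$ be
reflections~\eqref{eq:refl}. Call a set of indices $I$ \emph{free} if the
$\alpha_i$, $i\in I$, are linearly independent. Let $V_I$ be their span and
$c_I$ the restriction to $V_I$ of the ordered product of the $\rho_i$,
$i\in I$.

\begin{lemma}\label{lem:Michel}
(i) Suppose that for every free $I$ the eigenvalues of $c_I$ are roots of
unity. Then $K$ is the Gram matrix of a sequence of roots of a finite
Coxeter group.

(ii) Suppose that the Hurwitz orbit of $(\rho_1,\dots,\rho_n)$ is finite.
Then the span $V$ of the $\alpha_i$ is nondegenerate, and the $\rho_i$
generate a finite Coxeter group, acting on $V$ by its reflection
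representation and trivially on the complement $V^\perp$.
\end{lemma}
\begin{proof}
(i) For free $I$ write the principal submatrix as $K_I=S+S^{T}$, with $S$
upper unitriangular. In the basis $\alpha_i$ one has $c_I=-S^{-1}S^{T}$,
see~\cite{Michel}. Hence
\[
 \det K_I=\det(1-c_I),\qquad \Ker K_I=\Ker(1-c_I).
\]
The spectrum of $c_I$ is stable under inversion. So $\det K_I$ is a product
of numbers $0$, $2$ and $2-\zeta-\zeta^{-1}$ with $\zeta$ a root of unity,
and all its Galois conjugates are nonnegative. If $I$ is not free,
$\det K_I=0$. Taking $|I|=2$ we get $K_{ij}^2=2+\zeta+\zeta^{-1}$, so the
entries of $K$ are integers of a totally real number field $k$.

Thus $K$ and its Galois conjugates are positive semidefinite. Realize $K$ as
the Gram matrix of vectors spanning a Euclidean space. Their span over the
integers of $k$ is a free abelian group of finite rank. It is stable under
the reflections, and carries the invariant positive definite form
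$\Tr_{k/\mathbb Q}(x,x)$. Therefore the reflections generate a finite group.

(ii) Bring a free $I$ to the front. A power of the full twist fixes the
sequence, so some $c_I^m$ commutes with all $\rho_i$, $i\in I$. Then
$c_I^m\alpha_i=\pm\alpha_i$, and $c_I$ has finite order. It preserves the
nondegenerate bilinear form $S$. As $c_I$ is semisimple, $S$ is
nondegenerate on its fixed space $\Ker K_I$. But $S$ is skew there, so
$\dim\Ker K_I$ is even. By induction on $|I|$ the proper principal
submatrices of $K_I$ are invertible, so $\dim\Ker K_I\leqslant1$. Hence
$K_I$ is invertible. Choose $I$ with $V_I=V$ and apply~(i).
\end{proof}

\begin{proposition}\label{prop:nec}
The Gram matrix of an exact algebraic pencil is the Gram matrix of a
sequence of roots of a finite Coxeter group.
\end{proposition}
\begin{proof}
The $t^a$ and $H_i$ are algebraic functions of $u$. Choose a Zariski open
set of $u$ on which the $u_i$ are distinct and all branches of $t^a$ and
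$H_i^{\pm1}$ are holomorphic. The loops $\gamma$ in it along which the given
germs $t^a,H_i$ return to themselves form a subgroup of finite index. Its
image in the braid group has finite index too.

Take such a loop, and $\lambda_0$ larger than all $|u_i|$ on it.
Continuation along $\gamma\times\{\lambda_0\}$ is an isometry $U$ of $F$,
whose conjugacy class does not depend on $\lambda_0$. The braid $\gamma$
acts on $(\rho_1,\dots,\rho_n)$ as conjugation by $U$. Identify $F$ with the
space of $1$-jets at $u^0$. Then $U$ is the holonomy of the equation
$\nabla dx=0$ for the metric $\lambda_0G_{\lambda_0}$. As
$\lambda_0\to\infty$ this metric tends to $G_\infty$, whose affine functions
$1,t^a$ are single valued along $\gamma$. So the matrix of $U$ tends to the
identity, and $U$ is unipotent.

Now bring a free $I$ to the front by changing the paths. Choose $\gamma$
representing a nonzero power of the full twist on these strands. Then
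$U\alpha_i=\pm c_I^m\alpha_i$ for $i\in I$, with $m\ne0$. The isometry
$c_I^{-m}U$ of $V_I$ is an involution commuting with these $\rho_i$, hence
with $c_I$. Therefore $c_I^{2m}=U^2|_{V_I}$ is unipotent, and
Lemma~\ref{lem:Michel}(i) applies.
\end{proof}

\section{Algebraic pencils}\label{sec:alg}

We use a residue computation of the kind familiar from Frobenius structures
on Hurwitz spaces~\cite{DuRev}. No normalized Abelian differential enters
it, and for this reason the result is algebraic in every genus.

Fix distinct points $u_1,\dots,u_n$. An algebraic function $p(\lambda)$ with
values in $\hh$ and monodromy in $W$ will be called \emph{admissible} if it
is holomorphic away from the $u_i$, and near $u_i$ each branch has the form
\begin{equation}
 p=\sqrt{\lambda-u_i}\,f(\lambda)\,\alpha+q(\lambda),\qquad(q,\alpha)=0,
 \label{eq:adm}
\end{equation}
with $\alpha$ a root and $f,q$ holomorphic. Put $H_i=f(u_i)^2/2$. For
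$w\in W$ and $\nu>0$ let
\[
 n(\nu)=\sum_{-1-\nu<s<\nu}\dim\hh_s .
\]

\begin{lemma}\label{lem:res}
Let $\Lambda\in\hh_\nu$, let $A\subset\hh_\nu$ be a subspace, and let
$n=n(\nu)+2\dim A$. Consider a holomorphic family of admissible functions
over an $n$-dimensional base, with expansions at infinity
\[
 p=\sum_{s\leqslant\nu}p_s\lambda^s\in\Hw,\qquad p_\nu\in\Lambda+A .
\]
Then, $d$ being the differential along the base,
\begin{equation}
 \sum_iH_iu_i^{k}\,du_i^2=\sum_{s+s'=-1-k}(dp_s,dp_{s'}),\qquad k\geqslant0.
 \label{eq:moments}
\end{equation}
If the form with $k=0$ is nondegenerate, then~\eqref{eq:diag} is a pencil.
Flat coordinates of $G_\infty$ are components of the $p_s$. The components
of $p(\lambda)$ are affine for $G_\lambda$, with the scalar products of
$\hh^*$.
\end{lemma}
\begin{proof}
The form $(dp,dp)$ is $W$-invariant, hence rational in $\lambda$.
By~\eqref{eq:adm},
\[
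 (dp,dp)=\sum_i\frac{H_i\,du_i^2}{\lambda-u_i}+P(\lambda),\qquad
 P(\lambda)=\sum_{s+s'\geqslant0}(dp_s,dp_{s'})\lambda^{s+s'} .
\]
Expansion at infinity gives~\eqref{eq:moments}.

A nondegenerate form in dimension $n$ which has constant coefficients in the
differentials of $n$ functions is flat, and these functions are flat
coordinates. For $G_\infty$ the functions are the components of
$p_\nu-\Lambda\in A$, of $p_{-1-\nu}$ modulo $A^\perp$, and of $p_s$ with
$-1-\nu<s<\nu$. Their number is $n$.

The form $P(\lambda)$ involves $p_\nu-\Lambda$, the class of $p_{-\nu}$
modulo $A^\perp$, and $p_s$ with $-\nu<s<\nu$. These are $n-r$ functions,
since the spaces $\hh_s$ with $-1-\nu<s\leqslant-\nu$ add up to $\hh$.
Together with the $r$ components of $p(\lambda)$ they are flat coordinates
for $G_\lambda=(dp,dp)-P(\lambda)$, which is block diagonal in them.
\end{proof}

\begin{proposition}\label{prop:suff}
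Let the reflections in the roots $\alpha_1,\dots,\alpha_n$ generate an
irreducible finite Coxeter group $W$. There is an exact, quasihomogeneous,
algebraic pencil with Gram matrix $(\alpha_i,\alpha_j)$, whose flat
coordinates have nonnegative degrees.
\end{proposition}
\begin{proof}
For $u$ near a generic configuration $u^0$, take the $W$-cover of the
$\lambda$-line with these reflections as monodromies at the $u_i$. By the
Riemann existence theorem these covers form an algebraic family over a
finite cover of the configuration space. Let $w$, the product of the
reflections, be the monodromy along a large circle.

Let $\Oo$ be the space of admissible functions with this monodromy. Let
$\Oo^+$ be the larger space in which $f$ in~\eqref{eq:adm} may have a simple
pole. They are free $\Cbb[\lambda]$-modules of rank $r$, dual to each other
under the scalar product, and both embed in $\Hw$. The \emph{order} of an
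element is its leading exponent.

Nonzero elements of $\Oo$ have positive order, since a bounded one is
constant and $W$-invariant. Choose a basis $p^1,\dots,p^r$ of $\Oo$ whose
orders $\nu=\nu_1\leqslant\dots\leqslant\nu_r$ have the least sum. Its
leading coefficients are independent, for a relation inside one eigenspace
of $w$ would allow us to lower an order. The dual basis $q^j$ of $\Oo^+$
then has orders $-\nu_j$ and independent leading coefficients. The elements
of $\Oo$ of order at most $\nu$ form a holomorphic vector bundle
$\mathcal V$ near $u^0$. Let $m$ be its rank.

\emph{A general section of $\mathcal V$ has all $H_i\ne0$.} Fix $i$. For a
nonzero section the function $f$ in~\eqref{eq:adm} is not identically zero,
since otherwise $p$ would be orthogonal to the whole orbit $W\alpha$. Let
$k$ be the least order of vanishing of $f$ along $\lambda=u_i$ among local
sections. If $k\geqslant1$, then $\partial_i$ preserves $\mathcal V$ and
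lowers this order, which is absurd. So $k=0$. Moving $u^0$ slightly, we fix
a section $p$ with all $H_i(u^0)\ne0$.

\emph{All $\nu_j$ are at most $\nu+1$.} The derivatives $\partial_ip$ have
order at most $\nu$ and form a basis of $\Oo^+/\Oo$. For $s>\nu$ every
nonzero vector of $\hh_s$ is the leading coefficient of an element of
$\Oo^+$ of order $s$. Subtracting a combination of the $\partial_ip$, we get
the same for $\Oo$. If $\nu_j>\nu+1$, this fails for $s=\nu_j-1$ and the
leading coefficient of $p^j$.

\emph{The dimension count.} Consider the elements $\lambda^kq^j$,
$k\geqslant0$. In each order $s>-1-\nu$ there are $\dim\hh_s$ of them. In
order $-1-\nu$ there are $\dim\hh_\nu-m$, and there are none in lower
orders. Those of order at most $\nu$ span a space which maps onto
$\Oo^+/\Oo$ with kernel $\mathcal V$. Hence
\[
 n=n(\nu)+2(\dim\hh_\nu-m).
\]

The map $p\mapsto p_\nu$ embeds each fibre of $\mathcal V$ in $\hh_\nu$. Let
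$A$ be a complement of the image at $u^0$, and let $\Lambda=p_\nu(u^0)$.
Replace $p$ by the unique section with $p_\nu\in\Lambda+A$. It depends
algebraically on $u$, and Lemma~\ref{lem:res} gives an algebraic pencil. By
uniqueness $p$ is invariant under simultaneous translation of $u$ and
$\lambda$, and is homogeneous of degree $\nu$ in $(u,\lambda)$. So the
pencil is exact and quasihomogeneous, and $\deg p_s=\nu-s\geqslant0$. Its
vectors~\eqref{eq:refl} are the functions $(\alpha_i,p)$.
\end{proof}

Propositions~\ref{prop:nec} and~\ref{prop:suff} now give the first main
result. A reducible group is treated by taking a direct sum of pencils.

\begin{theorem}\label{thm:alg}
A symmetric matrix is the Gram matrix of an exact algebraic pencil if and
only if it is the Gram matrix of a sequence of roots of a finite Coxeter
group.
\end{theorem}

\begin{remark}
Every $w\in W$ is the product of a generating sequence of reflections, so
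every $\Hw$ occurs. The primitive classes are those for which $n=r$ is
possible. In general $\det(p^1,\dots,p^r)^2$ is proportional to
$\prod(\lambda-u_i)$, so $\sum\nu_j=n/2$. For $n=r$ this forces the $\nu_j$
to be the exponents $k_j/N\in(0,1)$ of $w$, where $N$ is its order. For a
regular class the flat coordinates then have degrees $(k_j+1)/N$, as
in~\cite{Pavlyk}.
\end{remark}

\section{Regular conjugacy classes and polynomial pencils}\label{sec:models}

Let $W$ be irreducible, $\nu>0$, and let $\Lambda\in\hh_\nu$ be regular. Put
$c_j=\pi_j(\Lambda)$; it vanishes unless $d_j\nu\in\Zbb$.

\begin{definition}
$B(W,\nu)$ is the affine space of polynomial curves
$a\colon\Cbb\to\hh/W$ such that $a_j(\lambda)-c_j\lambda^{d_j\nu}$ has
degree less than $d_j\nu$ for every $j$.
\end{definition}
We give the coefficient of $\lambda^k$ in $a_j$ the weight $d_j\nu-k>0$. The
polynomial $D(a(\lambda))$ has degree $rh\nu$ and leading coefficient
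$D(c)\ne0$. Let $u_i$ be its roots.

\begin{lemma}\label{lem:dim}
One has
\[
 \dim B(W,\nu)=rh\nu-\sum_j\lfloor(d_j-2)\nu\rfloor .
\]
So $\dim B(W,\nu)\leqslant rh\nu$, with equality if and only if
$(h-2)\nu<1$. Equality holds exactly in the cases~\eqref{eq:list}, and
there $c$ is unique up to a factor.
\end{lemma}
\begin{proof}
Put $x_j=(d_j-1)\nu$, so that $\sum x_j=rh\nu/2$ and
$\dim B=\sum\lceil\nu+x_j\rceil$. As $w$ is real, Theorem~\ref{thm:Springer}
shows that the $x_j$ and the $-x_j$ form the same multiset modulo $\Zbb$.
The function $\lceil\nu+x\rceil-x$ has period one. Summing it over both
multisets gives
\[
 \dim B-\sum x_j=\sum\lceil\nu-x_j\rceil+\sum x_j ,
\]
which is the formula.

Suppose $(h-2)\nu<1$. Some $c_j$ is nonzero, so $l=d_j\nu$ is a positive
integer with $(h-2)l<d_j\leqslant h$. If $h=2$, then $W=A_1$ and $l$ is
arbitrary. Let $h\geqslant3$. Then either $l=2$ and $d_j=h=3$, or $l=1$ and
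$d_j\in\{h,h-1\}$. If $h-1$ is a degree, so is $3$, and $W=A_r$. This
gives~\eqref{eq:list}. In each case exactly one $d_j\nu$ is an integer.
Regular vectors exist: take an eigenvector of a Coxeter element, or the
roots of $z^2-1$, $z^{r+1}-z$ and $z^3-1$ respectively.
\end{proof}

\begin{proposition}\label{prop:models}
If $(h-2)\nu<1$, then $B(W,\nu)$ carries an exact quasihomogeneous
polynomial pencil with canonical coordinates $u_i$. Its map $\sigma$ is
finite.
\end{proposition}
\begin{proof}
Put $n=rh\nu=\dim B$. Solve $\pi(p)=a(\lambda)$ near infinity by the
implicit function theorem:
\[
 p=\Lambda\lambda^\nu+\sum_{s<\nu}p_s\lambda^s\in\Hw .
\]
Here $p_s$ is a polynomial on $B$ of weight $\nu-s$. At the origin of $B$, a
variation $\delta p=v\lambda^s$ with $v\in\hh_s$ corresponds to
\[
 \delta a_j=d\pi_{j,\Lambda}(v)\,\lambda^{s+(d_j-1)\nu}.
\]
Suppose $s+(d_j-1)\nu$ is an integer. If $s>-1-\nu$, it exceeds $-1$ and so
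is nonnegative. If it is nonnegative, then
$s\geqslant-(h-1)\nu>-1-\nu$. By Theorem~\ref{thm:Springer}, the map
$t=(p_s)_{-1-\nu<s<\nu}$ thus has invertible differential at the origin. The
weights being positive, $t$ is a system of polynomial coordinates on $B$,
and $n=n(\nu)$.

The constant terms of $a$ are free, so a generic curve is transversal to the
discriminant and $p$ is admissible. Apply Lemma~\ref{lem:res} with $A=0$.
By~\eqref{eq:moments}, $G_\infty$ is constant and nondegenerate in the
coordinates $t$, and $G_\infty(L\,\cdot,\cdot)$ is polynomial. The
translations $a(\lambda)\mapsto a(\lambda-\tau)$ give exactness, and the
grading gives quasihomogeneity.

Finally let all $u_i$ vanish. Then $p$ is a polynomial in a root of
$\lambda$, and each $(\alpha,p)$ vanishes only at $\lambda=0$. Hence
$(\alpha,p)=(\alpha,\Lambda)\lambda^\nu$ for all roots. So
$\sigma^{-1}(0)=\{0\}$, and the graded map $\sigma$ is finite.
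\end{proof}

\begin{remark}\label{rem:models}
By~\eqref{eq:moments} the rank of $L(0)$ is $n-r$, which is zero only for
$\nu=1/h$. From $e(p)=-\partial_\lambda p$ we get
$e(p_s)=-(s+1)p_{s+1}$. So $e$ is not flat for $B(A_1,n/2)$ with
$n\geqslant3$ and for $B(A_2,2/3)$, and it is flat in the other cases.
\end{remark}

\section{Classification of polynomial pencils}\label{sec:class}

We first classify the recursion operator, using a single flat metric of the
pencil.

\begin{definition}
A \emph{cone} is a space $N=\Cbb^k$, graded by positive rational weights,
with a polynomial operator field $L$ such that the eigenvalues $u_i$ are
functionally independent and of weight one, $L=\diag(u_i)$ in the
coordinates $u_i$, and $e=\sum\partial_i$ is polynomial.
\end{definition}
On a cone $e$ lowers weights by one, so its flow $\varphi_\tau$ is
polynomial. It satisfies
\begin{equation}
 \varphi_\tau^*L=L+\tau,\qquad\chi(t,\lambda)=\chi(\varphi_{-\lambda}t,0).
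 \label{eq:flow}
\end{equation}
Let $\Delta=\{\det L=0\}$, and let $N^\circ$ be the open set where the $u_i$
are distinct local coordinates. The flow preserves $N^\circ$ and preserves
no component of $\Delta$. So every component of $\Delta$ meets $N^\circ$,
and $\det L$ is a reduced equation of $\Delta$.

\begin{lemma}\label{lem:pi1}
The group $\pi_1(N\setminus\Delta)$ is generated by a sequence of $k$
meridians of $\Delta$ whose Hurwitz orbit is finite.
\end{lemma}
\begin{proof}
By~\eqref{eq:flow}, the set $X=\{\chi\ne0\}\subset N\times\Cbb$ is isomorphic
to $(N\setminus\Delta)\times\Cbb$. Its part $X^\circ$ over $N^\circ$ is a
bundle of $k$-punctured planes, with the section $\lambda=1+\max|u_i|$. So
$\pi_1(X^\circ)$ is the semidirect product of a free group on $k$ meridians
and of $\pi_1(N^\circ)$, acting through the braid group. It maps onto
$\pi_1(X)$.

The section extends to the contractible space $N$, so $\pi_1(N^\circ)$ dies
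in $\pi_1(X)$. Thus the meridians generate $\pi_1(X)$, and their sequence is
fixed by the image of $\pi_1(N^\circ)$ in the braid group. This image has
finite index, because $\sigma$ is a finite covering over a Zariski open set.
\end{proof}

\begin{proposition}\label{prop:cone}
Let $(N,L)$ be a cone. Suppose that, for some $l\geqslant0$, the complement
of $\Delta\times\Cbb^l$ in a neighbourhood of $0\in N\times\Cbb^l$ carries a
holomorphic flat metric, of reflection type at the generic points of
$\Delta\times\Cbb^l$. Then $(N,L)$ is polynomially isomorphic to a product
of spaces from~\eqref{eq:list} with their recursion operators.
\end{proposition}
\begin{proof}
\emph{Step 1: $N$ is an orbit space.} By homogeneity the local fundamental
group of the complement is $\pi_1(N\setminus\Delta)$. By
Lemmas~\ref{lem:pi1} and~\ref{lem:Michel}(ii), it acts on affine functions
through a finite Coxeter group $W=\prod W_q$, the $W_q$ being irreducible.
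Let $\tilde N\to N$ be the corresponding finite normal cover. It is branched
exactly along $\Delta$ and has a single point $o$ over the origin.

Near $(o,0)\in\tilde N\times\Cbb^l$ the flat coordinates $x_j$ are single
valued. Outside a set of codimension two they are holomorphic local
coordinates. By normality the $x_j$ extend to functions, which we take to
vanish at $(o,0)$, and the $\partial/\partial x_j$ extend to commuting
derivations of the local ring. We use Zariski's argument. Taylor expansion
by these derivations maps the completed local ring onto $\Cbb[[x]]$. Both
rings are domains of the same dimension, so this is an isomorphism. Hence
$\tilde N$ is smooth at $o$, and $T_o\tilde N$ is the sum of the reflection
representations $\hh^{q}$ of the $W_q$ and a trivial representation.

The grading of $N$ lifts to a positive grading of $\tilde N$ commuting with
$W$. Let $\mathfrak m$ be the ideal of $o$. A graded $W$-stable complement
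of $\mathfrak m^2$ in $\mathfrak m$ identifies $\tilde N$ with
$T_o\tilde N$. By Schur's lemma the linear functions on $\hh^q$ have a
single weight $\nu_q>0$. So $N$ has homogeneous polynomial coordinates
\[
 (a^q,y)\colon\ N\ \cong\ \prod_q\hh^q/W_q\times\Cbb^{k-r},\qquad
 \det L=\mathrm{const}\cdot\prod_qD_q(a^q).
\]
Comparing weights, $k=\sum r_qh_q\nu_q$.

\emph{Step 2: a map to spaces of curves.} Put
$a^q(t,\lambda)=a^q(\varphi_{-\lambda}t)$. Its $j$-th component is
homogeneous of weight $d_j\nu_q$, if $\lambda$ has weight one.
By~\eqref{eq:flow},
\begin{equation}
 \chi(t,\lambda)=\mathrm{const}\cdot\prod_qD_q\bigl(a^q(t,\lambda)\bigr).
 \label{eq:chi}
\end{equation}
Since $\chi(0,1)=1$, we have $a^q(0,1)=\pi(\Lambda_q)$ with $\Lambda_q$
regular. Homogeneity gives
$a^q(0,\lambda)=\pi(\Lambda_q\lambda^{\nu_q})$. This is single valued, so
$e^{2\pi i\nu_q}\Lambda_q\in W_q\Lambda_q$. We obtain a graded polynomial
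map
\[
 \Phi\colon N\to\prod_qB(W_q,\nu_q),\qquad t\mapsto\bigl(a^q(t,\cdot)\bigr)_q .
\]

\emph{Step 3: $d\Phi$ is injective at the origin.} The fields
$\partial/\partial y_b$ are tangent to $\Delta$. At a point of $N^\circ$
where $u_i=0$, their $\partial_i$-components are therefore divisible by
$u_i$. So the fields $L^{-1}\partial/\partial y_b$ have no poles. Let
$\xi\in\Ker d\Phi_0$. For every $\lambda$ the vector
$d\varphi_{-\lambda}(\xi)$ is killed by all $da^q$, and so is a combination
of the $\partial/\partial y_b$ with coefficients polynomial in $\lambda$.
Pulling back by~\eqref{eq:flow} we get
\[
 \xi=\bigl(L(0)-\lambda\bigr)Y(\lambda)
\]
with $Y$ polynomial. The top degree term in $\lambda$ shows that $Y=0$, so
$\xi=0$.

\emph{Step 4.} By Step 3 and Lemma~\ref{lem:dim},
\[
 k\leqslant\sum_q\dim B(W_q,\nu_q)\leqslant\sum_qr_qh_q\nu_q=k .
\]
Thus every pair $(W_q,\nu_q)$ is in~\eqref{eq:list}, and $d\Phi_0$ is
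invertible. A positively graded map with this property is a polynomial
isomorphism. By~\eqref{eq:chi} it preserves the $u_i$, and hence $L$.
\end{proof}

The next lemma produces a grading when none is given.

\begin{lemma}\label{lem:cover}
Let $N$ be a smooth irreducible affine variety, or a smooth germ with
$\sigma=0$ at its base point. Let $L$ be a regular operator field on $N$,
generically equal to $\diag(u_i)$ in the coordinates $u_i$. Suppose that
$\sigma$ is finite, and unramified where the $u_i$ are distinct. Then
$(N,L)$ is a cone, respectively the germ of a cone at its origin.
\end{lemma}
\begin{proof}
The discriminant in the space of polynomials is invariant under scaling of
the roots. So a germ of a finite cover branched along it extends to a finite
normal algebraic cover of the whole space. In both cases call this cover
$N'$. The scaling action lifts to $N'$ after passing to a finite cover of
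$\Cbb^*$. Then $\Cbb[N']$ is a positively graded domain, whose vertex is the
only point over the origin. It is smooth there, so it is a polynomial ring.
The field $L$ is homogeneous and holomorphic near the vertex, hence
polynomial. The field $e$ is tangent to the discriminant. So its lift is
regular in codimension one, and therefore everywhere.
\end{proof}

\begin{theorem}\label{thm:poly}
For an exact polynomial pencil the following are equivalent.

(a) There are polynomial coordinates with positive weights for which the
$u_i$ have weight one.

(b) The map $\sigma$ is finite.

(c) After an affine change of coordinates the pencil is a direct sum of
constant multiples of the pencils $B(W,\nu)$ listed in~\eqref{eq:list}.

In particular (c) holds for every quasihomogeneous exact polynomial pencil
whose flat coordinates have positive degrees.
\end{theorem}
\begin{proof}
(c)$\Rightarrow$(b) is part of Proposition~\ref{prop:models}.

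(b)$\Rightarrow$(a). Where the $u_i$ are distinct they are holomorphic, and
$du_i\circ L=u_i\,du_i$ by continuity. As $e(u_i)=1$, the $du_i$ are nonzero
eigencovectors with distinct eigenvalues. So $\sigma$ is unramified there,
and Lemma~\ref{lem:cover} applies.

(a)$\Rightarrow$(c). The weights are rational, since the coordinates are
algebraic functions of $u$. The field $e$ is affine in $t$, being a Killing
field of $\eta$. So $(M,L)$ is a cone, and $G_0$ is of reflection type.
Proposition~\ref{prop:cone} identifies $(M,L)$ with a product of spaces
from~\eqref{eq:list}. It remains to compare $G_\infty$ with the product
$G'_\infty$ of their metrics.

The operator $T=(G'_\infty)^{-1}G_\infty$ and its inverse are polynomial,
and $T=\diag(\theta_i)$ in the coordinates $u_i$. Restrict $\theta_i$ to a
generic orbit $z\mapsto z\cdot t$ of $\Cbb^*$. It is a rational function of
$z$, and both $\theta_i$ and $\theta_i^{-1}$ are integral over $\Cbb[z]$. So
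it is constant on the orbit, and equal to an eigenvalue of $T(0)$. Hence the
$\theta_i$ are constants, and the spectral projectors of $T$ are polynomial.

Fix a factor $B(W,\nu)$, and let $I$ be the set of its indices at which
$\theta_i$ takes a given value. Then $\prod_{i\in I}(\lambda-u_i)$ and
$\sum_{i\in I}\partial_i$ are polynomial on this factor. If $W$ is of type
$A$, then $D(a(\lambda))$ is irreducible on $B\times\Cbb$, because $D$ is
irreducible and the $a_j(\lambda)$ are part of a coordinate system. For the
other groups $\nu=1/h$. The weights are then $d_j/h$, and the only
polynomial vector fields of weight $-1$ are the multiples of $e$. In either
case a nonempty $I$ contains all indices of the factor. So $T$ is a scalar
on each factor. Our isomorphism is now an isometry between constant metrics,
and is therefore affine.
\end{proof}

\begin{remark}
For a semisimple polynomial solution to WDVV with positive degrees, $L$ is
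the multiplication by the Euler field, so $L(0)=0$. By
Remark~\ref{rem:models} only the first line of~\eqref{eq:list} survives. The
canonical coordinates determine the multiplication, and we recover
Hertling's theorem.
\end{remark}

\section{Singular points of arbitrary pencils}\label{sec:local}

Without exactness there is no such list of pencils: for $n=1$ any
nonconstant polynomial $g(t)$ will do. The list still governs the points
where canonical coordinates collide.

\begin{definition}
A point of a holomorphic pencil is \emph{simple} if it is isolated in its
fibre of $\sigma$, and $\sigma$ is unramified at all nearby points with
distinct $u_i$.
\end{definition}
The second condition is mild. At a ramification point with distinct
eigenvalues one of the eigencovectors $du_i$ vanishes. So the condition can
fail only on hypersurfaces along which an eigenvalue is constant.

\begin{theorem}\label{thm:local}
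At a simple point of any pencil, the germ $(M,L)$ is biholomorphic to a
product of germs $\bigl(B(W,\nu),L+c\bigr)$ at the origin, where $(W,\nu)$
is in~\eqref{eq:list} and $c$ is a constant depending on the factor. All
such products occur.
\end{theorem}
\begin{proof}
Group the $u_i$ by their values at the point. The corresponding spectral
subbundles of $L$ are holomorphic, and generically they are spanned by
fields $\partial_i$. So they and their sums are integrable, and $(M,L)$
splits as a product; this is the splitting theorem of~\cite{BKM}.

Let $(N,L_N)$ be the factor with eigenvalue $c$. By Lemma~\ref{lem:cover},
$(N,L_N-c)$ is the germ of a cone. The metric $G_c$ on $M$ is flat,
holomorphic away from $\det(L_N-c)=0$, and of reflection type along this
hypersurface. Proposition~\ref{prop:cone} applies, the other factors playing
the role of $\Cbb^l$.

Conversely, take direct sums of the pencils $(\eta,g+c\eta)$ on the spaces
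$B(W,\nu)$. They are exact and have finite $\sigma$, so all their points are
simple.
\end{proof}

\section{Example: $W=A_2$, $\nu=2/3$}\label{sec:example}

For type $A$ a point of $B(W,\nu)$ is a plane curve, whose roots $z$ are the
components of $p(\lambda)$. The last three lines of~\eqref{eq:list} are
deformations of
\[
 z^2=\lambda^n,\qquad z^{r+1}=\lambda z,\qquad z^3=\lambda^2 .
\]
These are Arnold's simple boundary singularities $B_n$, $C_{r+1}$ and $F_4$,
with boundary $\lambda=0$~\cite{Arnold}. In the exceptional case we have the
elliptic curves
\[
 z^3=(b_1\lambda+b_2)z+\lambda^2+b_3\lambda+b_4 .
\]
Write a root as $z=z_++z_-$, where
\begin{align*}
 z_+&=\lambda^{2/3}\bigl(1+t_2\lambda^{-1}+t_4\lambda^{-2}+t_6\lambda^{-3}+\dots\bigr),\\
 z_-&=\lambda^{1/3}\bigl(t_1+t_3\lambda^{-1}+t_5\lambda^{-2}+\dots\bigr).
\end{align*}
The flat coordinates $t_1,\dots,t_4$ have degrees $\frac13,1,\frac43,2$.
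Since $z_+z_-$ and $z_+^3+z_-^3$ are polynomials in $\lambda$,
\[
 t_5=-t_1t_4-t_2t_3,\qquad
 t_6=-2t_2t_4-\tfrac13t_2^3-t_1^2t_5-t_1t_3^2 .
\]
After division by $3$, formula~\eqref{eq:moments} reads
\begin{align*}
 G_\infty&=2(dt_1dt_4+dt_2dt_3),\\
 G_\infty(L\,\cdot,\cdot)&=2(dt_1dt_6+dt_2dt_5+dt_3dt_4).
\end{align*}
Thus $\eta^{ab}=\delta_{a+b,5}$ and
\[
 g=\begin{pmatrix}
 0&1&-t_1&t_1^3-2t_2\\
 &0&-t_2&t_1^2t_2-2t_1t_3\\
 &&-2t_3&t_1^2t_3-t_2^2-3t_4\\
 &&&6t_1^2t_4+4t_1t_2t_3-2t_3^2
 \end{pmatrix},
\]
the lower triangle being given by symmetry. One checks directly that
$\Lie_eg=\eta$ for
\[
 e=-\frac23\frac{\partial}{\partial t_2}-\frac{t_1}{3}\frac{\partial}{\partial t_3}
 +\frac{t_2}{3}\frac{\partial}{\partial t_4}.
\]
This field is not constant, so the pencil does not come from a Frobenius
manifold.

For comparison, the class $D_4(a_1)$ of~\cite{Pavlyk} has $h=6$ and
$\nu=1/4$. It lies exactly on the boundary $(h-2)\nu=1$, in agreement with
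the square root in its potential.

\end{document}
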